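\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\zig}{\addtocounter{Thm}{1}\tag{\theThm}}

\begin{document}

\title[The growth of the stable stems]{The stable stems grow like $\exp(\log^3)$, and Morava modules of bounded height see almost none of them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $X$ be a nonzero finite $p$-local spectrum, such as the sphere. Davis and Torii, building on work of Devinatz and Hopkins, identified $L_{K(n)}(X)$ with the homotopy fixed points of the Morava module of $X$. We determine the order of growth of $\pi_\ast(X)$, and we show that these fixed points account for very little of it. For large $d$, the sum of the ranks of the groups $\pi_i(X)$ with $i \leq d$ lies between $p^{(\log_p d)^3/43}$ and $p^{(1/6+o(1))(\log_p d)^3}$. The upper bound is due to Burklund, who conjectured that it has the right order. The lower bound proves this conjecture, and shows that the stable stems grow faster than any polynomial. In contrast, the part detected by Morava modules of bounded height has rank $\exp(O(\log^2 d))$.
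\end{abstract}

\maketitle

\section{Introduction}

In this note, we find the rate at which the stable homotopy groups of spheres grow, up to a constant in the exponent. We then compare it with the rate of growth of the part that is visible $K(n)$-locally at bounded height.

To be precise, fix a prime $p$. Given a finitely generated $\mathbb{Z}_{(p)}$-module $A$, we call
\[\rk A = \dim_{\Fp}(A/pA)\]
its \emph{rank}. This is the least number of generators of $A$, so it does not increase on passing to a subquotient, and it is subadditive in extensions. For a finite $p$-local spectrum $X$, we set
\[\mathcal{R}_X(d) = \sum_{i \leq d} \rk \pi_i(X).\]

For $n \geq 1$, write $K(n)$ for Morava $K$-theory, $E_n$ for the Lubin--Tate spectrum, and $G_n$ for the extended Morava stabilizer group. Following \cite{DT}, we call $L_{K(n)}(E_n \wedge X)$ the \emph{Morava module} of $X$ at height $n$. The main theorem of \cite{DT}, which rests on \cite{DH}, is the equivalence
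\begin{equation}\label{dt}\zig
L_{K(n)}(X) \simeq (L_{K(n)}(E_n \wedge X))^{hG_n}
\end{equation}
for an arbitrary spectrum $X$. Much of the interest in (\ref{dt}) comes from the hope of understanding $\pi_\ast(S^0)$ one height at a time. Thus, it is natural to ask how large $\pi_\ast(S^0)$ is, and how much of it these fixed points detect.

The known bounds for the first question have been far apart. The image of $J$ shows that $\mathcal{R}_{S^0}(d)$ grows at least linearly. In their disproof of the telescope conjecture, Burklund, Hahn, Levy and Schlank \cite[Introduction]{BHLS} announced a consequence obtained with Carmeli and Yanovski: for each nonzero finite $X$, there is a $C$ such that $\mathcal{R}_X(d+C) - \mathcal{R}_X(d)$ tends to infinity. In particular, $\mathcal{R}_X(d)/d \to \infty$. We know of no superpolynomial lower bound in the literature. Indeed, from their computations through the $90$-stem, Isaksen, Wang and Xu \cite{IWX} conjectured that the logarithm of the product of the orders of the first $d$ two-primary stems grows only quadratically in $d$.

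In the other direction, Burklund \cite{big} proved that $\log \mathcal{R}_{S^0}(d) = O(\log^3 d)$, and that the $E_2$-term of the Adams spectral sequence does grow at this rate. Guided by a conjectural description of $v_n$-periodic homotopy due to Mahowald, Ravenel and Shick \cite{MRS}, he conjectured that the homotopy groups grow at this rate too. Our main result proves his conjecture, at every prime and for every finite spectrum.

\begin{Thm}\label{main}
Let $X$ be any nonzero finite $p$-local spectrum, and let
\[c = \frac{29 + 6\sqrt{6}}{1875} > \frac{1}{43}.\]
Then
\[c \;\leq\; \liminf_{d \to \infty} \frac{\log_p \mathcal{R}_X(d)}{(\log_p d)^3} \;\leq\; \limsup_{d \to \infty} \frac{\log_p \mathcal{R}_X(d)}{(\log_p d)^3} \;\leq\; \frac{1}{6}.\]
\end{Thm}

The new assertion is the first inequality; the last one is Burklund's bound. Theorem \ref{main} implies that the conjecture of Isaksen, Wang and Xu is false, and that it remains false if ``quadratically'' is replaced by ``polynomially.'' We do not determine whether the limit exists. Also, the theorem concerns sums of ranks. It gives no lower bound for a prescribed stem, and it does not imply the statement about windows of bounded length announced in \cite{BHLS}.

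There is an immediate consequence for smooth structures. Let $\Theta_i$ be the group of homotopy $i$-spheres. For $i \geq 5$, it maps onto a subgroup of index at most two in the cokernel of $J$ \cite{KM}, and the image of $J$ is cyclic. Hence $\rk (\Theta_i)_{(p)} \geq \rk \pi_i(S^0)_{(p)} - 2$. Since $c > 1/43$, Theorem \ref{main} gives the following.

\begin{Cor}
For every sufficiently large $d$, there is an $i \leq d$ such that $(\Theta_i)_{(p)}$ has rank at least $p^{(\log_p d)^3/43}$.
\end{Cor}

Now we turn to the second question. Let $F^s\pi_i(X)$ be the subgroup of elements of Adams--Novikov filtration at least $s$, and let $L_h$ denote localization with respect to the Johnson--Wilson spectrum $E(h)$.

\begin{Thm}\label{morava}
Let $X$ be any nonzero finite $p$-local spectrum.
\begin{enumerate}
\item[(a)] If $s(d) = \lceil d^{1/22} \rceil$, then
\[\lim_{d \to \infty} \frac{1}{\mathcal{R}_X(d)} \sum_{i \leq d} \rk F^{s(d)}\pi_i(X) = 1.\]
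\item[(b)] Fix $h \geq 1$, and let $\mathcal{V}_X^h(d)$ be the sum, over $i \leq d$, of the ranks of the images of the maps
\[\pi_i(X) \longrightarrow \pi_i(L_h(X)) \times \prod_{n=1}^{h} \pi_i\bigl((L_{K(n)}(E_n \wedge X))^{hG_n}\bigr).\]
Then $\mathcal{V}_X^h(d) \leq \exp(O(\log^2 d))$, and $\mathcal{V}_X^h(d)/\mathcal{R}_X(d) \to 0$.
\end{enumerate}
\end{Thm}

The nilpotence theorem \cite{DHS} implies that the $E_\infty$-term of the Adams--Novikov spectral sequence for $S^0$ vanishes above a curve $s = o(d)$. Part (a) shows that such a curve must grow at least like a power of $d$.

The idea behind Theorem \ref{main} is easy to state. Mahowald's Thom spectrum $y(n)$ has few cells. Its homotopy groups, through dimension roughly $2p^{2n}$, agree with the homology of $\Omega^3 S^{2p^n+1}$, and that homology is very large. A spectrum with few cells can have very large homotopy groups only if the sphere does. We therefore let $n$ grow with the stem. Since we never invert $v_n$, it does not matter whether our classes are $v_n$-periodic, and neither the telescope conjecture nor its failure plays a role. We prove Theorem \ref{main} in Section \ref{proof} and Theorem \ref{morava} in Section \ref{last}.

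\vspace{.1in}
\noindent
\textbf{Attribution.} The spectra $y(n)$ are due to Mahowald \cite{Mah}. The action of $\Omega^3 S^{2p^n+1}$ on $y(n)$, and the plan of computing $\pi_\ast(y(n))$ from the Snaith splitting of this space, are due to Mahowald, Ravenel and Shick \cite{MRS}. Lemma \ref{ss} is a variant of their spectral sequence. The expectation that $y(n)$ is responsible for growth of order $\exp(\log^3 d)$ is Burklund's \cite{big}. What we add is that enough classes survive for dimensional reasons alone, so that no conjecture about differentials is needed.

\section{The proof of Theorem \ref{main}}\label{proof}

We first fix some conventions. Homology has coefficients in $\Fp$ unless we say otherwise, and constants implicit in $O(-)$ may depend on $p$ and $X$. Suspending $X$ does not affect either theorem. So we assume that $X$ is connective, that $H_\ast(X)$ vanishes above degree $e$, and that there is a nonzero class
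\[x \in H_e(X).\]
Let $n \geq 1$ be an integer, to be chosen later, and put
\[k = p^n, \qquad G = \Omega^3 S^{2k+1}, \qquad R = \Sigma^\infty_+ G.\]

We recall the construction of $y(n)$. Let $S^0_p$ be the $p$-complete sphere, and let
\[\mu \colon \Omega^2 S^3 \to BGL_1(S^0_p)\]
be the double loop map that takes a generator of $\pi_1$ to the unit $1-p$. By a theorem of Mahowald for $p=2$ and of Hopkins for odd $p$, the Thom spectrum of $\mu$ is $H\Fp$ (see \cite{Mah} and \cite[Section 5]{AB}). Let $F$ be the homotopy fiber of the $k$th James--Hopf map $\Omega S^3 \to \Omega S^{2k+1}$. After looping, we have a fibration
\begin{equation}\label{fib}\zig
\Omega F \longrightarrow \Omega^2 S^3 \longrightarrow \Omega^2 S^{2k+1} = BG.
\end{equation}
We define $Y = y(n)$ to be the Thom spectrum of the restriction of $\mu$ to $\Omega F$. It is a connective ring spectrum, and the inclusion of the fiber induces a ring map $Y \to H\Fp$.

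The Thom spectra of the fibers of (\ref{fib}) form a local system on $BG$. Its value at the base point is $Y$, and its colimit is the Thom spectrum of $\mu$. In other words, $Y$ is a left $R$-module, and
\begin{equation}\label{orbits}\zig
S^0 \wedge_R Y = Y_{hG} \simeq H\Fp,
\end{equation}
with $Y \to Y_{hG}$ being the ring map above. Since $BG$ is $(2k-2)$-connected, the cofiber of this map is $(2k-1)$-connective. Thus $\pi_0(Y) = \Fp$, and if $Z$ is any $m$-connective spectrum, then
\begin{equation}\label{onto}\zig
\pi_i(Y \wedge Z) \to H_i(Z) \ \text{ is surjective for } i \leq m + 2k - 2.
\end{equation}

The second map in (\ref{fib}) is surjective in homology, and $H_\ast(Y) \cong H_\ast(\Omega F)$ is the following subalgebra of the dual Steenrod algebra \cite{Mah, MRS}:
\[H_\ast(Y) \cong \begin{cases} \Fp[\xi_1, \ldots, \xi_n] \otimes \Lambda(\tau_0, \ldots, \tau_{n-1}), & p \text{ odd},\\ \mathbb{F}_2[\xi_1, \ldots, \xi_n], & p = 2.\end{cases}\]
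In particular, the total dimension of $H_\ast(Y)$ in degrees at most $d$ is at most $2^n(d+1)^n$. This allows us to pass from $Y \wedge X$ to $X$.

\begin{Lem}\label{cells}
Each $\pi_i(Y \wedge X)$ is an $\Fp$-vector space, and for $d \geq 0$,
\[\sum_{i \leq d} \dim \pi_i(Y \wedge X) \;\leq\; 2^{n+1}(d+1)^n \, \mathcal{R}_X(d).\]
\end{Lem}

\begin{proof}
Since $p = 0$ in $\pi_0(Y)$, both $\pi_\ast(Y \wedge X)$ and $H_\ast(Y;\mathbb{Z})$ are $\Fp$-vector spaces. Also, $\dim H_a(Y;\mathbb{Z}) \leq \dim H_a(Y)$. The Atiyah--Hirzebruch spectral sequence converging to $\pi_{a+b}(Y \wedge X)$ has $E^2$-term
\[H_a(Y;\pi_b(X)) \cong \bigl(H_a(Y;\mathbb{Z}) \otimes \pi_b(X)\bigr) \oplus \mathrm{Tor}\bigl(H_{a-1}(Y;\mathbb{Z}), \pi_b(X)\bigr).\]
This group has dimension at most $(\dim H_a(Y) + \dim H_{a-1}(Y)) \cdot \rk \pi_b(X)$. Now sum over $0 \leq a, b \leq d$.
\end{proof}

Next, we describe $R$. By May's approximation theorem \cite{May}, $R$ is the free $\mathbb{E}_3$-algebra on the spectrum $S^{2k-2}$, as an augmented algebra. Hence $R$ is the underlying ring spectrum of a graded one,
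\[R \simeq \bigvee_{j \geq 0} D_j, \qquad D_j = \Sigma^\infty \mathrm{Conf}_j(\mathbb{R}^3)_+ \wedge_{\Sigma_j} (S^{2k-2})^{\wedge j},\]
and the augmentation is the projection to $D_0 = S^0$. This is the Snaith splitting \cite{Snaith}, and we call $j$ the \emph{weight}. For $j \geq 1$, the space $\mathrm{Conf}_j(\mathbb{R}^3)/\Sigma_j$ has the homotopy type of a complex of dimension $2(j-1)$. Therefore,
\begin{equation}\label{thin}\zig
D_j \text{ has cells only in dimensions } i \text{ with } j(2k-2) \leq i \leq 2kj-2.
\end{equation}
For $z \in H_i(D_j)$, we define the \emph{defect} of $z$ to be
\[\delta(z) = 2kj - i.\]
It is additive on products.

The ring $H_\ast(R)$ was computed by F.~Cohen \cite[Part III]{CLM}. We need only the following part of the answer: $H_\ast(R)$ contains a polynomial algebra on classes $y_{a,b}$, for $a, b \geq 1$, where $y_{a,b}$ has weight $p^{a+b}$ and degree
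\[|y_{a,b}| = \begin{cases} 2p^b(kp^a - 1) - 2, & p \text{ odd},\\ 2^b(2^{a+1}k - 1) - 1, & p = 2.\end{cases}\]
(If $\iota$ is the bottom class, then in lower indexing, $y_{a,b}$ is $\beta Q_{p-1}^{\,b}\beta Q_{2(p-1)}^{\,a}\iota$ for odd $p$, and $Q_1^bQ_2^a\iota$ for $p=2$.) The defect of $y_{a,b}$ is $2p^b+2$ in the first case and $2^b+1$ in the second. So at every prime,
\begin{equation}\label{size}\zig
|y_{a,b}| \leq 2p^{n+a+b} \qquad \text{and} \qquad \delta(y_{a,b}) \leq 4p^b.
\end{equation}

\begin{Lem}\label{ss}
There is a strongly convergent spectral sequence
\[E^1_{j,i} = H_i(D_j \wedge X) \Longrightarrow \pi_i(Y \wedge X), \qquad d^r \colon E^r_{j,i} \to E^r_{j+r,\,i-1} \quad (r \geq 1).\]
Every class in the image of $\pi_i(D_j \wedge Y \wedge X) \to H_i(D_j \wedge X)$ is a permanent cycle.
\end{Lem}

\begin{proof}
Let $R_{\geq j} = \bigvee_{l \geq j} D_l$, which is a graded right $R$-module. The cofiber of $R_{\geq j+1} \to R_{\geq j}$ is $D_j$. This graded module is concentrated in a single weight, so $R$ acts on it through the augmentation. Hence each left $R$-module $M$ has a natural filtration
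\[\cdots \to R_{\geq 2} \wedge_R M \to R_{\geq 1} \wedge_R M \to R \wedge_R M = M,\]
whose $j$th layer is $D_j \wedge (S^0 \wedge_R M)$.

Take $M = Y \wedge X$. By (\ref{orbits}), the $j$th layer is $D_j \wedge H\Fp \wedge X$. The $j$th term of the filtration is $j(2k-2)$-connective, so the filtration is finite in each degree. This gives the spectral sequence and its convergence.

Now take the free module $M' = R \wedge Y \wedge X$. Its filtration is by the wedge summands $R_{\geq j} \wedge Y \wedge X$, so its spectral sequence has no differentials. The action map $M' \to M$ is $R$-linear. On the $j$th layers, it induces the map
\[D_j \wedge Y \wedge X \to D_j \wedge H\Fp \wedge X\]
given by $Y \to Y_{hG}$. The second claim follows by naturality.
\end{proof}

The next lemma is the main step. Generators of small weight cannot support differentials, and classes of small defect cannot receive them.

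\begin{Lem}\label{survive}
Suppose that $e \leq 2k-2$. Let $\mathcal{M}$ be the set of monomials $z$ in the classes $y_{a,b}$ with $a + b \leq n$ that satisfy $\delta(z) \leq 2k$. Then the classes $z \otimes x$, for $z \in \mathcal{M}$, are permanent cycles in the spectral sequence of Lemma \ref{ss}, and they are linearly independent in its $E^\infty$-term.
\end{Lem}

\begin{proof}
Let $1 \leq j \leq k$. By (\ref{thin}), $D_j$ is $j(2k-2)$-connective, and its homology vanishes above degree $j(2k-2) + 2k-2$. So (\ref{onto}) shows that $\pi_\ast(D_j \wedge Y) \to H_\ast(D_j)$ is surjective. In particular, $y_{a,b}$ lifts to $\pi_\ast(R \wedge Y)$ whenever $a + b \leq n$. Since $R \wedge Y \to R \wedge H\Fp$ is a ring map that preserves weights, each $z \in \mathcal{M}$ lifts to $\pi_\ast(D_j \wedge Y)$, where $j$ is the weight of $z$. By (\ref{onto}) again, $x$ lifts to $\pi_e(Y \wedge X)$. Using the multiplication of $Y$, we obtain a lift of $z \otimes x$ to $\pi_\ast(D_j \wedge Y \wedge X)$. Thus $z \otimes x$ is a permanent cycle, by Lemma \ref{ss}.

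If $z \in \mathcal{M}$ has weight $j$, then $z \otimes x \in E^1_{j,i}$, where
\[i = 2kj - \delta(z) + e \geq 2k(j-1) + e.\]
A differential entering this bidegree has its source in degree $i+1$ and in some weight $j' \leq j-1$. But $H_\ast(D_{j'} \wedge X)$ vanishes above degree $2kj' + e \leq 2k(j-1)+e$, by (\ref{thin}) if $j' \geq 1$, and trivially if $j'=0$. So no nonzero differential enters this bidegree. The classes $z \otimes x$ are linearly independent in $E^1$, and hence they remain so in $E^\infty$.
\end{proof}

\begin{Rk}
Take $X = S^0$. The first paragraph of the preceding proof shows that every class of weight at most $k$ is a permanent cycle, and the classes of larger weight begin in degree $2k^2-2$. Hence
\[\pi_i(y(n)) \cong H_i(\Omega^3 S^{2p^n+1}) \qquad \text{for } i < 2p^{2n}-2.\]
This alone yields the lower bound of Theorem \ref{main} with $1/48$ in place of $c$. The use of the defect improves the constant.
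\end{Rk}

We can now prove the lower bound. Given a large $d$, let
\[L = \lfloor \log_p(d-e) \rfloor, \qquad \lambda = \frac{9+\sqrt{6}}{25}, \qquad n = \lfloor \lambda L \rfloor.\]
Since $1/3 < \lambda < 1/2$, we have $2n \leq L \leq 3n$ and $e \leq 2k-2$ once $d$ is large enough. Let $T$ be the set of pairs $(a,b)$ of positive integers with $a+b \leq n$. It has at most $n^2/2$ elements. For $(a,b) \in T$, put
\[m(a,b) = \min(n-b,\; L-n-a-b).\]
Consider the monomials
\[z = \prod_{(a,b) \in T} y_{a,b}^{\,r_{a,b}}, \qquad 0 \leq r_{a,b} \leq \frac{p^{m(a,b)}}{2n^2}.\]
By (\ref{size}), each of them satisfies
\[\delta(z) \leq \frac{n^2}{2} \cdot \frac{4p^n}{2n^2} = k \qquad \text{and} \qquad |z| \leq \frac{n^2}{2} \cdot \frac{2p^L}{2n^2} \leq d-e.\]
So $z \in \mathcal{M}$, and $z \otimes x$ has degree at most $d$. There are at least $p^{m(a,b)}/(2n^2)$ choices for each exponent $r_{a,b}$. Therefore, Lemma \ref{survive} gives
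\begin{equation}\label{count}\zig
\log_p \sum_{i \leq d} \dim \pi_i(Y \wedge X) \;\geq \sum_{(a,b) \in T} m(a,b) - O(L^2 \log L).
\end{equation}

To evaluate the sum on the right, write $u = L-2n$. Then $0 \leq u \leq n$, and $m(a,b) = (n-b) - \max(a-u,0)$. Hence
\begin{align*}
\sum_{(a,b) \in T} m(a,b) & = \sum_{b=1}^{n} (n-b)^2 - \sum_{a=u}^{n} (a-u)(n-a) \\
& = \frac{n^3}{3} - \frac{(3n-L)^3}{6} + O(L^2) \\
& = \Bigl(\frac{\lambda^3}{3} - \frac{(3\lambda-1)^3}{6}\Bigr)L^3 + O(L^2).
\end{align*}
Our choice of $\lambda$ satisfies $2\lambda^2 = 3(3\lambda-1)^2$. So the coefficient of $L^3$ equals
\[\frac{(3\lambda-1)^2}{6} = \frac{(2+3\sqrt{6})^2}{3750} = c.\]
Finally, the factor $2^{n+1}(d+1)^n$ in Lemma \ref{cells} is $p^{O(L^2)}$. Combining that lemma with (\ref{count}), we conclude that
\begin{equation}\label{lower}\zig
\log_p \mathcal{R}_X(d) \geq c\,(\log_p d)^3 - O\bigl((\log d)^2 \log\log d\bigr).
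\end{equation}

It remains to prove the upper bound. As in \cite{big}, it comes from counting monomials in a May spectral sequence. We give the argument in a form that keeps track of the Adams--Novikov filtration, since we need this in Section \ref{last}.

\begin{Lem}\label{upper}
Let $d \geq p$ and $\ell = \log_p d$. Uniformly for $1 \leq s \leq d+1$, we have
\[\sum_{i \leq d} \rk\bigl(\pi_i(X)/F^s\pi_i(X)\bigr) \leq p^{N}, \qquad \text{where } N = \min\Bigl(\frac{\ell^3}{6},\; \frac{\ell^2}{2}\log_p s\Bigr) + O(\ell^2).\]
Also, $F^{d+1}\pi_i(X) = 0$ for all $i \leq d$.
\end{Lem}

\begin{proof}
Write $\Ext^{\sigma,t}(M)$ for $\Ext^{\sigma,t}_{BP_\ast BP}(BP_\ast, M)$. Since $X$ is connective, the reduced cobar complex shows that $\Ext^{\sigma,t}(BP_\ast X) = 0$ for $t < 2\sigma$. Thus only bidegrees with $\sigma \leq d$ and $t \leq 2d$ contribute to the stems $i \leq d$. This proves the last claim. It also shows that the sum in question is at most
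\[\sum_{\sigma < s,\ t \leq 2d} \rk \Ext^{\sigma,t}(BP_\ast X).\]

By Landweber's filtration theorem \cite{Land}, the comodule $BP_\ast X$ has a finite filtration whose quotients are nonnegative suspensions of comodules $BP_\ast/I_q$. Here $q \geq 0$ and $I_q = (p, v_1, \ldots, v_{q-1})$. Furthermore, $\Ext^{\sigma,t}(BP_\ast)/p$ embeds in $\Ext^{\sigma,t}(BP_\ast/p)$. So it suffices to bound the corresponding sum for $BP_\ast/I_q$, with $q \geq 1$.

Filter $BP_\ast/I_q$ by the powers of the invariant ideal $I_\infty = (p, v_1, v_2, \ldots)$, and then filter each quotient by degree. The result is finite in each degree. Its subquotients are copies of $BP_\ast/I_\infty$, one for each monomial in $v_q, v_{q+1}, \ldots$, and only $p^{O(\ell^2)}$ of these monomials have degree at most $2d$. Also,
\[\Ext(BP_\ast/I_\infty) = \Ext_P(\Fp,\Fp), \qquad P = \Fp[t_1,t_2,\ldots].\]

The May spectral sequence for $P$ (see \cite[Sections 3.2 and 4.3]{green}) has an $E_1$-term that is a tensor product of factors indexed by the pairs $(a,b)$ with $a \geq 1$ and $b \geq 0$. The factor indexed by $(a,b)$ is the cohomology of the Hopf algebra $\Fp[t]/(t^p)$, where $t$ is primitive of degree $2p^b(p^a-1) \geq p^{a+b}$. This factor has one basis element in each cohomological degree $r \geq 0$, and the internal degree of that element is at least $rp^{a+b}$. Hence
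\[\sum_{\sigma < s,\ t \leq 2d} \dim \Ext_P^{\sigma,t}(\Fp,\Fp) \;\leq \prod_{p^{a+b} \leq 2d} \min\Bigl(s,\; 1 + \frac{2d}{p^{a+b}}\Bigr).\]
The product has $\ell^2/2 + O(\ell)$ factors, and the sum of $\ell - a - b$ over its index set is $\ell^3/6 + O(\ell^2)$. Since $\log_p s = O(\ell)$, the two entries of the minimum give the two asserted bounds.
\end{proof}

Taking $s = d+1$ in Lemma \ref{upper} gives
\[\log_p \mathcal{R}_X(d) \leq \tfrac{1}{6}(\log_p d)^3 + O(\log^2 d).\]
Together with (\ref{lower}), this completes the proof of Theorem \ref{main}.

\section{The proof of Theorem \ref{morava}}\label{last}

We keep the conventions of Section \ref{proof}, and we write
\[\mathcal{Q}_X(d,s) = \sum_{i \leq d} \rk\bigl(\pi_i(X)/F^s\pi_i(X)\bigr).\]
The properties of the rank recalled in the introduction imply that
\begin{equation}\label{sandwich}\zig
\mathcal{R}_X(d) - \mathcal{Q}_X(d,s) \;\leq\; \sum_{i \leq d} \rk F^s\pi_i(X) \;\leq\; \mathcal{R}_X(d).
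\end{equation}
For $s = \lceil d^{1/22} \rceil$, Lemma \ref{upper} gives
\[\mathcal{Q}_X(d,s) \leq p^{(\log_p d)^3/44 + O(\log^2 d)}.\]
Since $1/44 < c$, the estimate (\ref{lower}) shows that $\mathcal{Q}_X(d,s)/\mathcal{R}_X(d) \to 0$. By (\ref{sandwich}), part (a) follows.

For part (b), let $J$ be the fiber of the unit $S^0 \to BP$, so that $F^s\pi_i(X)$ is the image of $\pi_i(J^{\wedge s} \wedge X)$. By the work of Hopkins and Ravenel on the smash product theorem, $L_h(S^0)$ lies in the thick ideal generated by $E(h)$ (see \cite[Chapter 8]{orange} and \cite[Section 5]{HS}). Hence it lies in the thick ideal generated by $BP$. The spectra $Z$ for which $J^{\wedge s} \wedge Z \to Z$ is null for some $s$ form a thick ideal that contains $BP$. So there is an integer $s_h$ such that
\[J^{\wedge s_h} \wedge L_h(S^0) \to L_h(S^0)\]
is null. Since $L_h(X) \simeq L_h(S^0) \wedge X$, it follows that $F^{s_h}\pi_i(X)$ maps to zero in $\pi_i(L_h(X))$, for every $i$.

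If $1 \leq n \leq h$, then the map $X \to L_{K(n)}(X)$ factors through $L_h(X)$. By (\ref{dt}), the whole map in part (b) therefore factors through $\pi_i(X)/F^{s_h}\pi_i(X)$. Applying Lemma \ref{upper} with the fixed value $s = s_h$, we obtain
\[\mathcal{V}_X^h(d) \leq \mathcal{Q}_X(d,s_h) \leq \exp(O(\log^2 d)),\]
with an implied constant that now also depends on $h$. Comparing this with (\ref{lower}) shows that $\mathcal{V}_X^h(d)/\mathcal{R}_X(d) \to 0$, which finishes the proof of Theorem \ref{morava}.

\end{document}
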